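\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\HT}{HT}
\DeclareMathOperator{\WW}{W}
\DeclareMathOperator{\Ha}{Ha}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ur}{ur}
\DeclareMathOperator{\lc}{lc}
\DeclareMathOperator{\cd}{cd}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Qbar}{\overline{\mathbb Q}_p}
\newcommand{\Zbar}{\overline{\mathbb Z}_p}
\newcommand{\Fbar}{\overline{\mathbb F}_p}
\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\KK}{\mathbb K}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\GF}{\mathcal G_F}
\newcommand{\XX}{\mathcal X}
\newcommand{\Xr}{\mathcal X_{\mathrm{red}}}
\newcommand{\YY}{\mathcal Y}
\newcommand{\Ss}{\mathcal S}
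\newcommand{\OO}{\mathcal O}
\newcommand{\MM}{\mathfrak M}
\newcommand{\bG}{\mathbf G}
\newcommand{\bN}{\mathbf N}
\newcommand{\rb}{\bar\rho}
\title{Potentially crystalline lifts with prescribed Frobenius}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $F$ be a sufficiently ramified $p$-adic field. We show that every $n$-dimensional mod $p$ representation of its Galois group whose wild ramification is small compared with that of $F$ has potentially crystalline lifts with prescribed regular Hodge--Tate weights, inertial type and Frobenius eigenvalues. The prescribed data need only belong to some irreducible representation with the right determinant. For $n\ge3$ we exclude finitely many residue fields. The proof rests on a theorem about substacks of small codimension in the Emerton--Gee stack.
\end{abstract}

\tableofcontents

\section{Introduction}
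Fix a prime $p$ and a finite extension $F$ of $\Qp$. We write $\varpi$ for a uniformizer, $e$ for the ramification index, $q$ for the order of the residue field and $\GF$ for the absolute Galois group. A potentially crystalline representation $\rho:\GF\to\GL_n(\Zbar)$ has three basic invariants: its labelled Hodge--Tate weights $\HT(\rho)$, the semisimplification $\WW(\rho)$ of its Weil--Deligne representation, and its reduction modulo the maximal ideal. The second records the inertial type together with the eigenvalues of Frobenius. The first two determine $\det\rho$. We ask which triples occur.

For $F=\Qp$ and $n=2$, Pa\v{s}k\=unas \cite[Thm.~1.2]{pas} used unitary completions of locally algebraic representations to construct lifts with given weights and inertial type, and noted that his method leaves the Frobenius eigenvalues undetermined. Over $\Qp$ they cannot be prescribed, since an irreducible two-dimensional crystabelline representation is determined by $\HT$ and $\WW$. We show that over a sufficiently ramified field they can be prescribed exactly, in every dimension.

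For a continuous $\rb:\GF\to\GL_n(\Fbar)$, let $\delta(\rb)$ be the least integer $\delta\ge1$ such that $\varpi^\delta$ lies in the different of the extension of $F$ cut out by $\rb$. It equals $1$ if $\rb$ is tame, in particular if $\rb$ is semisimple.

\begin{thm}\label{A}
For each $n\ge2$ there is a constant $C(n)$, independent of $p$ and $F$, with the following property. Assume that $n=2$ or $q\ge4n^{n^2+n+1}$. Let $\rho_0:\GF\to\GL_n(\Zbar)$ be potentially crystalline with regular weights, and irreducible over $\Qbar$. Let $\rb:\GF\to\GL_n(\Fbar)$ be a continuous representation such that
\begin{itemize}
\item[(a)] $\det\rb$ is the reduction of $\det\rho_0$;
\item[(b)] $e\ge C(n)\,q\,\delta(\rb)$.
\end{itemize}
Then $\rb$ has a potentially crystalline lift $\rho:\GF\to\GL_n(\Zbar)$ with $\HT(\rho)=\HT(\rho_0)$ and $\WW(\rho)\cong\WW(\rho_0)$.
\end{thm}

The bound does not depend on the weights, the type or the slopes, and $\rb$ need not be semisimple or generic. In the crystabelline case $\rho_0$ can be replaced by inequalities. Let $v_F(\varpi)=1$, and normalize so that a crystalline character with weights $(h_\sigma)_{\sigma:F\to\Qbar}$ has as $\WW$ a character $\alpha$ of $F^\times$ with $v_F(\alpha(\varpi))=\sum_\sigma h_\sigma$.

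\begin{thm}\label{B}
Assume that $n=2$ or $q\ge4n^{n^2+n+1}$. Let $h_{\sigma,1}<\dots<h_{\sigma,n}$ be integers, and let $\alpha_1,\dots,\alpha_n$ be smooth characters of $F^\times$, ordered by increasing $v_F(\alpha_j(\varpi))$. Suppose that
$$\sum_{j\le i}v_F(\alpha_j(\varpi))>\sum_\sigma\sum_{j\le i}h_{\sigma,j}\qquad(0<i<n),$$
with equality for $i=n$. Then every $\rb$ which satisfies {\rm(b)} and has the determinant dictated by these data has a lift $\rho$ with weights $(h_{\sigma,j})$ and $\WW(\rho)=\alpha_1\oplus\dots\oplus\alpha_n$.
\end{thm}

For example, let $p$ be large and $F=\Qp(\mu_{p^2})$. For every $k\ge2$ and \emph{every} $a$ in the maximal ideal of $\Zbar$, the trivial two-dimensional representation has a crystalline lift of weights $(0,k-1)$ whose Frobenius has characteristic polynomial $x^2-ax+p^{k-1}$.

Emerton and Gee \cite[Thm.~6.4.4]{eg} proved that every $\rb$ has a crystalline lift of some regular weight. Lifts with more control of the weights or the inertial type are constructed in \cite{ghls} and \cite{bartlett}, and their existence in general is the subject of the Breuil--M\'ezard conjecture. None of these prescribes Frobenius. Dousmanis \cite{dous} observed that over $\mathbb Q_{p^2}$ the weights and the characteristic polynomial of Frobenius do not determine the reduction. Another precedent is that two-dimensional semisimple representations acquire all possible Serre weights when $e$ is large, see \cite{gs}.

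Some restriction on $\rb$ is needed, since a tr\`es ramifi\'ee extension has no Barsotti--Tate lift at all. Some restriction on $\rho_0$ is needed too, since ordinary slopes force a reducible reduction. We do not know whether the condition on $q$ is necessary for $n\ge3$; it is used only in \S\ref{diagonal}. Our constants are effective but large, and the method gives nothing for unramified $F$. We work only on the Galois side and prove nothing new about unitary completions.

Theorem \ref{A} is deduced from a statement in characteristic $p$. Let $\XX$ be the Emerton--Gee stack of rank $n$ for $F$.

\begin{thm}\label{C}
For $n\ge2$ and $c\ge0$ there is a constant $C(n,c)$ with the following property. Assume that $n=2$ or $q\ge4n^{n^2+c+1}$. Let $\YY\subseteq\Xr$ be a geometrically irreducible closed substack of codimension at most $c$, defined over a finite field $\FF$, such that
\begin{itemize}
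\item[(1)] all $\Fbar$-points of $\YY$ have the same determinant $\psi$;
\item[(2)] some $\FF[[s]]$-point of $\YY$ gives an absolutely irreducible representation $\GF\to\GL_n(\FF((s)))$.
\end{itemize}
Then $\YY$ contains every $\rb$ with $\det\rb=\psi$ and $e\ge C(n,c)\,q\,\delta(\rb)$.
\end{thm}

Here is an outline of the proof. When $e$ is large, any Frobenius matrix of small height over $\Fbar[[u]]$ defines a point of $\XX$ (\S\ref{matrices}), so we can test $\YY$ against explicit families of matrices. A general point of $\YY$ is triangular. Triangular representations with a fixed diagonal form a cone, and subcones always meet at the vertex. So $\YY$ has bounded codimension in a family of triangular matrices, for certain diagonals (\S\ref{triangular}). Hypothesis (2) lets us send the diagonal to infinity while the representation has a limit. A dimension count at the limit gives bounded codimension for all diagonals (\S\ref{diagonal}).

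The main step, in \S\ref{halving}, halves this codimension. An equivariant class forces $\YY$ through a torus fixed point at which a large upper triangular cone and a large lower triangular cone meet. The codimensions of $\YY$ in the two cones add up to at most the original one. After finitely many repetitions $\YY$ contains an entire cone, and the closure of that cone contains all matrices of smaller height with the right determinant.

In \S\ref{lifts} we apply this to the reductions of the representations with given $\HT$ and $\WW$. They have codimension at most $n$, whatever the weights are, and hypothesis (2) follows from the maximum modulus principle. No individual reduction is ever computed.

\section{Notation}
Put $d=[F:\Qp]$, $q=p^f$, $\ell=n(n-1)/2$ and $k=\Fbar$. We embed the residue field $k_F$ in $k$. The letter $\FF$ denotes a finite subfield of $k$ containing $k_F$, enlarged when necessary. A power series over $k$ always has its coefficients in some $\FF$.

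Let $G=\GL_n$, with diagonal torus $T$ and upper and lower unipotent subgroups $N$, $N^-$. Let $\bG$, $\bN$, $\bN^-$ be their groups of points over $k[u]/u^e$, regarded as varieties over $k$. We represent their elements by polynomial matrices of degree less than $e$. The leading principal $i\times i$ minor is $\Delta_i$. For $\mu\in\ZZ^n$ we write $u^\mu$ for the diagonal matrix with entries $u^{\mu_i}$ and put $\sigma_i(\mu)=\mu_1+\dots+\mu_i$. The \emph{gaps} of $\mu$ are the numbers $\mu_{i+1}-\mu_i$. Put $\eta=(0,1,\dots,n-1)$.

The codimension of a closed set is the least codimension of a component, and is infinite for the empty set. We constantly use the following fact.
\begin{itemize}
\item[(D)] Under a morphism of smooth irreducible varieties, or of smooth formal germs, every component of the preimage of an irreducible closed set of codimension $r$ has codimension at most $r$.
\end{itemize}

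By \cite[Thm.~1.2.1]{eg}, $\Xr$ is an algebraic stack of finite type and pure dimension $d\ell$, whose $k$-points are the $n$-dimensional representations of $\GF$ over $k$. If $\YY\subseteq\Xr$ is irreducible and closed and contains $\rb$, it cuts out a quotient $R_{\YY}$ of the framed deformation ring of $\rb$. This ring is versal, so there is a flat morphism $\Spec R_{\YY}\to\YY$, and $\dim R_{\YY}=n^2+\dim\YY$; see \cite[\S\S3.6, 4.8]{eg}.

\section{Frobenius matrices of small height}\label{matrices}
Let $\OO^\flat$ be the ring of integers of the tilt of $\mathbb C_p$, and let $u\in\OO^\flat$ be given by compatible $p$-power roots of $\varpi$. Then $\OO^\flat/u^e=\OO_{\mathbb C_p}/p$, and $\gamma(u)/u\equiv1\pmod{u^e}$ for $\gamma\in\GF$. For a finitely generated $\FF$-algebra $A$, let $\OO^\flat_A$ be the $u$-adic completion of $\OO^\flat\otimes_{k_F}A$, and let $\varphi$ be the $A$-linear $q$-th power map. By \cite[Prop.~2.7.8]{eg}, $\XX(A)$ is the groupoid of projective \'etale $\varphi$-modules of rank $n$ over $\OO^\flat_A[1/u]$ with a commuting continuous semilinear action of $\GF$. (We have kept one of the $f$ factors of the tensor product over $\FF_p$ used there, and the $f$-th power of its Frobenius.) A representation $V$ corresponds to $V\otimes_{k_F}\OO^\flat[1/u]$.

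A matrix $X$ has \emph{height} at most $H$ if $X$ and $u^HX^{-1}$ are integral. We call $X\in M_n(A[[u]])$ \emph{small} if its height is less than $e/4n$. We write $X\sim X'$ if $X'=Y^{-1}X\varphi(Y)$ with $Y\in G(A((u)))$. From now on $e>4nq$. The next two lemmas are versions of standard constructions, see \cite[\S2]{pr} and \cite{cl}.

\begin{lem}\label{absorb}
Let $X$ be a matrix of height at most $H$ over $A[[u]]$ or $\OO_A^\flat$. Let $(q-1)w>H$ and $Z\equiv1\pmod{u^w}$. There is a unique $Y\equiv1\pmod{u^w}$ with $ZX=Y^{-1}X\varphi(Y)$.
\end{lem}
\begin{proof}
The map $Y\mapsto X\varphi(Y)X^{-1}Z^{-1}$ is a contraction of $1+u^wM_n$.
\end{proof}

\begin{lem}\label{V}
A small matrix $X$ defines $V(X)\in\XX(A)$, compatibly with base change and with determinants, such that:
\begin{itemize}
\item[(i)] if $X'$ is small and $X'\sim X$ or $X'\equiv X\pmod{u^e}$, then $V(X')\cong V(X)$;
\item[(ii)] if $X$ is upper triangular, then $V(X)$ has a flag with graded pieces $V(X_{11}),\dots,V(X_{nn})$, the first being a subobject;
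\item[(iii)] the characters $V(tu^b)$, for $t\in k^\times$ and $0\le b\le q-2$, are distinct and are all the characters $\GF\to k^\times$. The character $\ur_t:=V(t)$ is unramified, and $V(tX)=V(X)\otimes\ur_t$.
\end{itemize}
\end{lem}
\begin{proof}
Let $H<e/4n$ bound the heights involved. We have $\gamma(X)X^{-1}\equiv1\pmod{u^{e-H}}$. By Lemma \ref{absorb} there is $M_\gamma\equiv1\pmod{u^{e-H}}$ with $\gamma(X)=M_\gamma^{-1}X\varphi(M_\gamma)$, and it is the only solution congruent to $1$ modulo $u^{H+1}$. Uniqueness gives the cocycle relation, and $M_\gamma$ is a uniform limit of continuous functions of $\gamma$. Let $V(X)$ be the free module on which $\varphi$ and $\gamma$ have matrices $X$ and $M_\gamma$. The compatibilities and (ii) follow from the construction.

Suppose $X'=Y^{-1}X\varphi(Y)$. The equation $\varphi(Y)=X^{-1}YX'$ shows that $Y$ has a pole of order at most $H$, and the same holds for $Y^{-1}$. So $Y^{-1}M_\gamma\gamma(Y)\equiv1\pmod{u^{e-3H}}$, and by uniqueness this is the cocycle of $X'$. Congruence modulo $u^e$ implies $\sim$ by Lemma \ref{absorb}. This proves (i). Finally, $V(u)$ acquires a $\varphi$-invariant basis after multiplication by $u^{-1/(q-1)}$. So inertia acts on it through a character of order $q-1$, which gives (iii).
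\end{proof}

\begin{lem}\label{different}
If $\delta=\delta(\rb)$ and $e>16nq\delta$, then $\rb\cong V(X)$ for some $X$ of height at most $4q\delta$.
\end{lem}
\begin{proof}
Let $V$ be the space of $\rb$ over $\FF$ and let $F'$ be the splitting field. Put $S=\FF[u]/u^e=\FF\otimes_{k_F}\OO_F/p$, $\mathcal L=V\otimes_{k_F}\OO_{F'}/p$ and $\MM=\Tr_{F'/F}\mathcal L$. Let $(a_i)$ be a basis of $\OO_{F'}$ over $\OO_F$, and let $(b_i)$ be $\varpi^\delta$ times the dual basis for the trace form, so that $b_i\in\OO_{F'}$. The natural map $\MM\otimes_{\OO_F}\OO_{F'}\to\mathcal L$ and the map $y\mapsto\sum\Tr(a_iy)\otimes b_i$ compose to $u^\delta$ in either order.

Hence $(u^\delta\MM)^{[F':F]}$ is a quotient of $\mathcal L\cong S^{n[F':F]}$. So $u^\delta\MM$ has $n$ generators over $S$, and their span over $\OO_{F'}$ contains $u^{2\delta}\mathcal L$. Also $u^\delta\mathcal L^{\GF}\subseteq\MM$, because $\varpi^\delta$ is a trace. Lift the generators to the columns of a matrix $Y$ over $\OO^\flat_\FF$. Then $Y$ has height at most $2\delta$, and
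$$\rb(\gamma)\gamma(Y)\equiv Y,\qquad u^{2\delta}\varphi(Y)\equiv YX_0\pmod{u^e}$$
for some $X_0\in M_n(\FF[u])$.

Put $H=4q\delta$. In the basis $u^{2\delta}Y$, the matrix of $\varphi$ has height at most $H$ and is congruent to $X:=u^{2\delta(q-2)}X_0$ modulo $u^{e-H}$, and the matrices of $\GF$ are congruent to $1$ modulo $u^{e-H}$. By Lemma \ref{absorb}, a change of basis congruent to $1$ modulo $u^{e-2H}$ makes the matrix of $\varphi$ equal to $X$. By uniqueness, the action of $\GF$ is then that of $V(X)$.
\end{proof}

Our test families are products. Let $\mu^1,\dots,\mu^m\in\ZZ_{\ge0}^n$ have all gaps at least $h\ge1$, and let $\mu$ be their sum. For $g\in G(A[[u]])^m$ put
\begin{equation}\label{product}
X(g)=u^{\mu^1}g_1\cdots u^{\mu^m}g_m,\qquad \Ha_i(g)=\prod_j\Delta_i(g_j).
\end{equation}
The following is an analogue of the theory of the canonical subgroup, with the $\Ha_i$ as Hasse invariants.

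\begin{lem}\label{flag}
Let $0\le a\le h/2$ and $t\in T(A)$. Suppose that $\Ha_i(g)\equiv t_1\cdots t_iu^a\pmod{u^{a+1}}$ for $i<n$, and that $\Ha_n(g)\equiv t_1\cdots t_n\pmod u$. Put $\nu=\mu+(a,0,\dots,0,-a)$. Then there are a lower unipotent $\Lambda\equiv1\pmod{u^{h-a}}$ and a diagonal $y\equiv1\pmod u$ such that
$$U=(\Lambda y)^{-1}X(g)\,\varphi(\Lambda y)$$
is upper triangular with diagonal $u^\nu t$, and its $i$-th row is divisible by $u^{\nu_i-a}$.
\end{lem}
\begin{proof}
For $i<n$ the matrix $B_i=u^{-\sigma_i(\mu)}\bigwedge^iX(g)$ is integral. Modulo $u^h$, all its rows but the first vanish, and its top left entry is $\Ha_i(g)$. Let $\Lambda\equiv1\pmod{u^{h-a}}$ be lower unipotent, and let $x_i$ be the first column of $\bigwedge^i\Lambda$. As $q(h-a)\ge h$, the first coordinate of $B_i\varphi(x_i)$ is $u^a$ times a unit with constant term $t_1\cdots t_i$. The other coordinates are divisible by $u^h$.

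So $X(g)\varphi(\Lambda)=\Lambda'U'$ with $\Lambda'$ lower unipotent and $U'$ upper triangular. The entries of $\Lambda'$ are ratios of these coordinates to the first one, so $\Lambda'\equiv1\pmod{u^{h-a}}$. Changing $\Lambda$ by a multiple of $u^w$ changes $\Lambda'$ by a multiple of $u^{qw+h-2a}$. Thus $\Lambda\mapsto\Lambda'$ has a unique fixed point, and for it the diagonal of $U'$ is $u^\nu t\beta$ with $\beta\equiv1\pmod u$. Take $y=\prod_{j\ge0}\varphi^j(\beta)$.

The last assertion holds because $U_{11}\cdots U_{i-1,i-1}U_{ij}$ is an $i\times i$ minor of $U$, and so is divisible by $u^{\sigma_i(\mu)}$.
\end{proof}

Let $\bG^m_{\mathrm{ord}}\subset\bG^m$ be the open set where all $\Ha_i$ are units. The case $a=0$ gives a morphism
\begin{equation}\label{pi}
\pi:\bG^m_{\mathrm{ord}}\to T\times\bN,\qquad \pi(g)=(t,x)\ \text{ where }\ U\equiv u^\mu tx.
\end{equation}
It satisfies $\pi(1,\dots,1,tx)=(t,x)$. Conjugating $X(g)$ by an element of $T$ conjugates $x$ by the same element.

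\section{Triangular families}\label{triangular}
Until the end of \S\ref{halving}, $\YY$ is as in Theorem \ref{C}, and we assume $d>c_1:=n^2+c$. Let $\Ss$ be the set of small matrices $X$ over $k$ such that $V(zX)\in\YY$ for some $z\in k^\times$.

Write $\lc(X)$ for the leading coefficient of $\det X$, and $\psi=V(t_\psi u^{b_\psi})$. If $V(zX)\in\YY$, then $z^n\lc(X)=t_\psi$. So in any algebraic family of small matrices whose determinants have constant valuation, $\Ss$ is the image of a closed set under a finite map, and is closed.

For $t\in T$, let $\cd(\mu,t)$ be the codimension in $\bN$ of
$$Z(\mu,t)=\{x\in\bN:u^\mu tx\in\Ss\}.$$

\begin{lem}\label{cone}
{\rm(i)} Every component of $Z(\mu,t)$ contains $1$, and the set of $t$ with $\cd(\mu,t)\le r$ is closed.

{\rm(ii)} If $\mu-\mu'=(q-1)\kappa$ with $\kappa\in\ZZ^n$ non-decreasing, then $\cd(\mu',t)\le\cd(\mu,t)$.
\end{lem}
\begin{proof}
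The set $Z(\mu,t)$ is stable under conjugation by $T$, which contracts $\bN$ to $1$. Together with semicontinuity of fibre dimension along $T\times\{1\}$, this gives (i). For (ii), note that $u^{\mu'}tx\sim u^\mu t\,(u^{-q\kappa}xu^{q\kappa})$, and apply (D) to the endomorphism $x\mapsto u^{-q\kappa}xu^{q\kappa}$ of $\bN$.
\end{proof}

\begin{prop}\label{start}
There are $b\in[0,q-2]^n\cap\ZZ^n$, an irreducible locally closed $E\subseteq T$, an algebraically closed valued field $(\KK,v)$ containing $k$ with value group $\mathbb R$, and $t\in E(\KK)$, such that:
\begin{itemize}
\item[(i)] $\cd(\mu,y)\le c_1$ for all $y\in E(k)$ and all $\mu\equiv b\pmod{q-1}$ with $u^\mu$ small;
\item[(ii)] $v(t_1\cdots t_i)>0$ for $0<i<n$, and $v(t_1\cdots t_n)=0$.
\end{itemize}
\end{prop}
\begin{proof}
There are finitely many irreducible representations of dimension at most $n$ up to unramified twist. By the construction of families of extensions in \cite[\S\S5.4, 5.5]{eg}, $\Xr$ is covered by the images of finitely many varieties. Each carries a successive extension of objects $r_1\otimes\ur_{t_1},\dots,r_j\otimes\ur_{t_j}$, with $r_i$ fixed irreducible representations and $t_i$ invertible functions.

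Choose an irreducible subvariety $\mathcal B$ of one of them which maps dominantly to $\YY$. After shrinking, $\mathcal B$ is flat over $\YY$ and over its image $E\subseteq\Gm^j$, which is locally closed. The fibre of $\mathcal B$ over any $y\in E(k)$ then has image of dimension at least $d\ell-c-n$ in $\YY$.

Let $P$ be the standard parabolic subgroup with block sizes $\dim r_i$, and let $\mathfrak n_P$ be the Lie algebra of its unipotent radical. Consider the homomorphisms $\GF\to P$ with Levi part $\bigoplus r_i\otimes\ur_{y_i}$. They factor through a fixed finite quotient, because $\GF$ is topologically finitely generated and the unipotent radical is nilpotent of bounded exponent. So they form a scheme $H_y$ of finite type, which maps to $\XX$.

A cocharacter contracts $H_y$ to the split representation. The tangent space there is $Z^1(\GF,\mathfrak n_P)$, of dimension at most $(d+2)\dim\mathfrak n_P$ by the Euler characteristic formula. The preimage $Z_y$ of $\YY$ in $H_y$ is stable under the cocharacter, so it has dimension at least $d\ell-c-n=(d+2)\ell-c_1$ at the split point. Since $d>c_1$, this forces $\dim\mathfrak n_P=\ell$. Hence $j=n$, and we may take $r_i=V(u^{b_i})$.

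The germ of $H_y$ at the split point embeds in a smooth germ in which $Z_y$ has codimension at most $c_1$. By Lemma \ref{V}(ii), the family $V(u^\mu yx)$ maps the formal germ of $\bN$ at $1$ to $H_y$, compatibly with the maps to $\XX$. Now (D) gives (i).

For (ii), let $R_{\YY}$ be the versal ring at the closed point of the point in hypothesis (2). The absolutely irreducible locus of $\Spec R_{\YY}$ is open and non-empty. By flatness, the preimage of the image of $\mathcal B$ is open and dense. The intersection of these two sets contains a one-dimensional point. After a finite extension we obtain a $(\varphi,\Gamma)$-module $D$ over $A=\FF[[s]]$ whose Galois representation is absolutely irreducible over $K=\FF((s))$, and whose base change to $K$ comes from $\mathcal B(K)$. This defines $t\in E(K)$, and we embed $K$ in a field $\KK$ as required. Hypothesis (1) gives $t_1\cdots t_n\in k^\times$.

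Let $z$ be a uniformizer of the cyclotomic field of norms, so that $D$ is free over $A((z))$ and the $q$-Frobenius sends $z$ to $z^q$. Twist $\bigwedge^iD$ by $(r_1\cdots r_i)^{-1}$. Over $K((z))$, the $i$-th step of the flag gives a $\Gamma$-invariant vector $x$ in this module, whose coordinates satisfy
$$x=(t_1\cdots t_i)^{-1}B\,x(z^q)$$
for a matrix $B$ over $A((z))$. Suppose $v(t_1\cdots t_i)\le0$. Then every coefficient of $x$ of large degree is an $A$-linear combination of coefficients of lower degree. So a non-zero multiple of $x$ is defined over $A((z))$. The kernel of the wedge product with $x$ is then a $(\varphi,\Gamma)$-submodule of $D$ of rank $i$. For $0<i<n$ its $s$-adic completion contradicts irreducibility.
\end{proof}

For a positive multiple $M$ of $q-1$ and an integer $r\ge0$, consider the statement
\begin{itemize}
\item[$(*_{M,r})$] there is $b\in[0,q-2]^n\cap\ZZ^n$ such that $\cd(M\eta+b,t)\le r$ for \emph{all} $t\in T$.
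\end{itemize}
We will prove it for a bounded $r$, and then reduce $r$ to $0$ at the cost of dividing $M$ by a constant.

\section{Varying the diagonal}\label{diagonal}
Put $c_2=c_1+n$ and $c_3=c_2+n+c_2\ell$.

\begin{prop}\label{alldiag}
Assume that $n=2$ or $q\ge4n^{c_1+1}$. Let $h\ge2c_3$ be a multiple of $q-1$ with $3n^{c_1+1}h<e/4n$. Then $(*_{h,c_3})$ holds.
\end{prop}
\begin{proof}
Take $b$, $E$ and $t$ from Proposition \ref{start}. If $n=2$, then $t_1/t_2$ is not constant on $E$. So the scalar multiples of $E$ are dense in $T$, and Lemma \ref{cone}(i) finishes the proof.

Now let $n\ge3$ and $m=c_1+1$. Use the family \eqref{product} with
$$\mu^1=2h\eta+b,\qquad\mu^j=2n^{j-1}h\eta\quad(2\le j\le m).$$
All gaps are at least $h$, and $u^{\mu^1}g_1\cdots u^{\mu^j}g_j$ has height at most $(2n^j-1)h$. Every matrix below has height at most $3n^mh$, and so is small. Let $Q$ be the union of the components of codimension at most $c_2$ of $\{g\in\bG^m:X(g)\in\Ss\}$.

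\emph{Step 1: symmetries.} The set $Q$ is stable under scaling of $g_m$, and under
\begin{equation}\label{gauge}
g_j\mapsto x_j^-\tau_j^{-1}g_j\tau_{j+1},\qquad x_j^-\in N^-,\quad\tau_j\in T,\quad\tau_{m+1}=\tau_1.
\end{equation}
As these transformations form a connected group, it is enough to see that they preserve the condition $X(g)\in\Ss$. The $\tau_j$ conjugate $X(g)$ by $\tau_1$. The element $x_j^-$ multiplies $X(g)$ on the left by the conjugate of $u^{\mu^j}x_j^-u^{-\mu^j}$ under the preceding factors. The gaps of $\mu^j$ exceed the height of the product of these factors by at least $h$, so this conjugate is congruent to $1$ modulo $u^h$. Lemma \ref{absorb} applies because $q-1>2n^m-1$.

\emph{Step 2: a limit point.} Let $y\in E(k)$, and let $Z$ be a component of $Z(\mu,y)$ of codimension at most $c_1$. By (D), $\pi^{-1}(\{y\}\times Z)\subseteq Q$. Consider the constant triangular tuples $(x_1,\dots,x_{m-1},yx_m)$ with $x_j\in N$. Since $1\in Z$, those in $\pi^{-1}(\{y\}\times Z)$ have codimension at most $c_1<m$ in $N^m$. So one of them has the property that, for every $i<n$, some member has a non-zero $(i,i+1)$-entry.

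The existence of such a tuple in $Q$ is a constructible condition on $y$, so it holds for $t\in E(\KK)$ as well. By Lemma \ref{integral}, a transformation \eqref{gauge} makes that tuple integral. These transformations preserve $\Ha_i$, and $\Ha_i=t_1\cdots t_i$ has positive valuation for $i<n$. Reducing, we see that $Q$ contains a tuple $g^0\in G(k)^m$ with $\Ha_i(g^0)=0$ for all $i<n$.

\emph{Step 3: a dimension count.} Let $D_a\subseteq\bG^m$ be defined by $\Ha_i\equiv0\pmod{u^a}$ for all $i<n$. Each $D_a$ contains $g^0$. Put
$$\zeta(a)=\dim_{g^0}(Q\cap D_a)+a(n-1).$$
This function is non-decreasing by Krull's theorem, and $\zeta(0)\ge\dim\bG^m-c_2$. Lemma \ref{contact} gives $\zeta(a)\le\dim\bG^m$. So $\zeta(a)=\zeta(a+1)$ for some $a\le c_2$.

Let $\Sigma$ be a component of $Q\cap D_a$ of maximal dimension among those through $g^0$. Then $\dim\Sigma\ge\dim D_a-c_2$. Let $\beta_i$ be the coefficient of $u^a$ in $\Ha_i$ for $i<n$, and let $\beta_n$ be the constant term of $\Ha_n$. The equations $\beta_1=\dots=\beta_{n-1}=0$ have codimension $n-1$ in $\Sigma$ at $g^0$. By scaling, $\beta_n$ is non-constant on each component of their zero set. Therefore $\beta:\Sigma\to\mathbb A^n$ is dominant.

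So for a dense set of $t'\in T$, the fibre $\Sigma'$ of $\beta$ over $(t'_1\cdots t'_i)_i$ has dimension at least $\dim D_a-c_2-n$. The group $\bN$ acts freely on $D_a$ by right multiplication on $g_m$, and preserves $\beta$. Some orbit therefore meets $\Sigma'$ in codimension at most $c_2+n$. In other words, there is $g\in\Sigma'$ such that $\{x\in\bN:X(g)x\in\Ss\}$ has codimension at most $c_2+n$.

\emph{Step 4: return to a cone.} Apply Lemma \ref{flag} to $g$. It gives $U$ with diagonal $u^\nu t'$. Since $\varphi(\Lambda)\equiv1\pmod{u^{q(h-a)}}$, we have
$$X(g)x\sim U\varphi(\Lambda y)^{-1}x\,\varphi(\Lambda y)\equiv U\varphi(y)^{-1}x\,\varphi(y)\pmod{u^{q(h-a)}}.$$
As $q\ge4n^m$, the number $(q-1)(h-a)$ exceeds the height of these matrices. So by Lemma \ref{absorb} the congruence implies $\sim$. Hence $\Ss$ has codimension at most $c_2+n$ in $U\bN$.

Let $\mathcal U$ be the affine space of upper triangular matrices modulo $u^e$ with diagonal $u^\nu t'$ and $i$-th row divisible by $u^{\nu_i-a}$. The $j$-th column of $Ux$ varies over a coset of the lattice spanned by the preceding columns of $U$. This lattice has colength $(j-1)a$ in $\bigoplus_{i<j}u^{\nu_i-a}k[[u]]$. So $U\bN$ has codimension $a\ell$ in $\mathcal U$, and $\Ss$ has codimension at most $c_3$ in $\mathcal U$.

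Conjugation by $T$ contracts $\mathcal U$ to $u^\nu t'$, so (D) gives $\cd(\nu,t')\le c_3$. By Lemma \ref{cone}(i) this holds for all $t'\in T$. The gaps of $\nu$ are at least $2h$, so Lemma \ref{cone}(ii) lets us replace $\nu$ by $h\eta+b'$, where $b'\in[0,q-2]^n$ is congruent to $\nu$ modulo $q-1$.
\end{proof}

\section{Halving the codimension}\label{halving}
The first lemma is the dimension inequality familiar from the theory of flips.

\begin{lem}\label{flip}
Let $\Gm$ act linearly on $V=V^+\oplus V^-$, with positive weights on $V^+$ and negative weights on $V^-$. Let $Q$ be a stable irreducible closed subset of codimension $r$ containing $0$. Then the codimensions of $Q\cap V^+$ in $V^+$ and of $Q\cap V^-$ in $V^-$ have sum at most $r$.
\end{lem}
\begin{proof}
Choose homogeneous systems of parameters for the two cones $Q\cap V^\pm$, and let $Q'$ be their common zero set in $Q$. It is stable and meets $V^+\cup V^-$ only at $0$. This union is the fibre of $V\to V/\!/\Gm$ through $0$. So $Q'\to V/\!/\Gm$ is quasi-finite near $0$, and the points of $Q'$ near $0$ are fixed. Hence $0$ is isolated in $Q'$, and $\dim Q\le\dim(Q\cap V^+)+\dim(Q\cap V^-)$.
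\end{proof}

\begin{lem}\label{cube}
Let $\Phi$ be a polynomial of degree at most $r$ which is not identically zero on $\{\pm1\}^m$. Every point of $\{\pm1\}^m$ can be changed in at most $r$ coordinates to a point where $\Phi\ne0$.
\end{lem}
\begin{proof}
Write $\Phi$ as a multilinear polynomial in the $\{0,1\}$-valued variables which record the changed coordinates. Change the coordinates occurring in a monomial of least degree.
\end{proof}

We use equivariant classes, also called multidegrees; see \cite{edg} and \cite[Ch.~8]{ms}. A subvariety $Q$ of codimension $r$ in a representation of $\Gm^m$, stable under the action, has a class $\Phi\in\ZZ[z_1,\dots,z_m]$ of degree $r$. If a cocharacter $\epsilon\in\ZZ^m$ fixes a point outside $Q$, then $\Phi(\epsilon)=0$. If $\epsilon$ preserves an affine subspace, acts on it with non-zero weights of one sign, and $Q$ meets it properly in a non-empty set, then $\Phi(\epsilon)\ne0$. Indeed, $\pm\Phi(\epsilon)$ is then a positive combination of degrees of weighted cones.

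\begin{prop}\label{half}
Let $m=24r+8$, and let $M$ be a positive multiple of $q-1$ with $nmM<e/4n$. Then $(*_{mM,r})$ implies $(*_{M,\lfloor r/2\rfloor})$.
\end{prop}
\begin{proof}
Use the family \eqref{product} with $\mu^1=M\eta+b$ and $\mu^j=M\eta$ for $j\ge2$. Put $\xi(z)=\mathrm{diag}(z^{n-1},z^{n-3},\dots,z^{1-n})$. Let $\Gm^m$ act on the vector space $M_n(k[u]/u^e)^m$ by
$$g_j\mapsto\xi(z_j)^{-1}g_j\,\xi(z_{j+1}),$$
with indices modulo $m$. This conjugates $X(g)$ by $\xi(z_1)$.

By hypothesis, $\{(t,x):u^\mu tx\in\Ss\}$ has a component $Z$ of codimension $r_0\le r$ which dominates $T$. Choose $t^0$ over which the fibre of $Z$ is non-empty and of pure codimension $r_0$, and put $\mathbf A=\{(1,\dots,1,t^0x):x\in\bN\}$. Let $Q$ be the closure of a component of $\pi^{-1}(Z)$ which meets $\mathbf A$. It is stable under $\Gm^m$, and $X(g)\in\Ss$ for $g\in Q\cap\bG^m$.

By (D), $Q$ has codimension at most $r_0$, while $Q\cap\mathbf A$ has codimension at least $r_0$ in $\mathbf A$. So both codimensions equal $r_0$, and the intersection is proper. The class $\Phi$ of $Q$ therefore satisfies $\Phi(1,\dots,1)\ne0$.

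Put $l=m/4=6r+2$. Apply Lemma \ref{cube} to the sequence of $l$ plus signs, then $2l$ minus signs, then $l$ plus signs. We get $\epsilon\in\{\pm1\}^m$ with $\Phi(\epsilon)\ne0$ and
\begin{equation}\label{signs}
\Bigl|\sum_j\epsilon_j\Bigr|\le2r,\qquad\sum_{j>l}\epsilon_j\le-(4r+2),\qquad\sum_{j>3l}\epsilon_j\ge4r+2.
\end{equation}
Let $w$ be the antidiagonal permutation matrix. Put $w_j=1$ if $\epsilon_j=1$, and $w_j=w$ otherwise. For every $t\in T$, the point $(w_1w_2,\dots,w_{m-1}w_m,w_mtw_1)$ is fixed by $\epsilon$, and so lies in $Q$.

In this point, replace the $l$-th entry by $w_lxw_{l+1}$ and the $3l$-th entry by $w_{3l}x^-w_{3l+1}$, where $(x,x^-)\in\bN\times\bN^-$. Then
$$w_1X(g)w_1=u^{\nu'}x\,u^{\nu''}x^-u^{\nu'''}t,$$
where $\nu'$, $\nu''$, $\nu'''$ are the sums of the $w_j\mu^j$ over $j\le l$, over $l<j\le3l$ and over $j>3l$. The cocharacter $\epsilon$ acts on $\bN\times\bN^-$ by conjugation by $\xi$. By (D) and Lemma \ref{flip}, $\Ss$ has codimension at most $r/2$ in one of the two families $x^-=1$ and $x=1$.

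Suppose it is the first. Define $\kappa\in\ZZ^n$ by $\nu'+\nu''+\nu'''+(q-1)\kappa=M\eta+w_1b$, and put $\theta=\nu''+\nu'''+q\kappa$. Modulo constant vectors,
$$\theta\equiv\Bigl(\sum_{j>l}\epsilon_j+\frac q{q-1}\bigl(1-\sum_j\epsilon_j\bigr)\Bigr)M\eta.$$
So $\theta$ is non-increasing by \eqref{signs}, and $x\mapsto u^\theta xu^{-\theta}$ is an endomorphism of $\bN$. Conjugation by $u^\kappa$ gives
$$u^{M\eta+w_1b}\,x\,t\sim u^{\nu'}(u^\theta xu^{-\theta})\,u^{\nu''+\nu'''}t.$$
By (D), $\cd(M\eta+w_1b,t)\le r/2$.

In the second case, conjugate by $w$. This replaces $\epsilon$ by $-\epsilon$, and the same calculation at the position $3l$ gives $\cd(M\eta+ww_1b,wtw)\le r/2$. By Lemma \ref{cone}(i), each of the two conclusions holds on a closed subset of $T$. So one of them holds on all of $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Put $\delta=\delta(\rb)$ and $M=12(q-1)\delta$. Let $r_0=c_3$ and $r_{i+1}=\lfloor r_i/2\rfloor$, and put $h=M\prod_{r_i>0}(24r_i+8)$. Since $h/(q\delta)$ is bounded in terms of $n$ and $c$, a suitable $C(n,c)$ ensures all the lower bounds on $e$ and $d$ used so far. Propositions \ref{alldiag} and \ref{half} give $(*_{M,0})$. That is, for some $\mu=M\eta+b$, all the matrices $u^\mu tx$ lie in $\Ss$.

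Those with $\det t=t_\psi$ form an irreducible family. It is covered by the translates, under the $n$-th roots of unity, of the closed set where $V(u^\mu tx)\in\YY$. So that set is the whole family. Let $\Ss_0$ be the set of small $X$ with $V(X)\in\YY$. By \eqref{pi} with one factor, and by density, $\Ss_0$ contains every $u^\mu g$ with $g\in G(k[[u]])$ and $\lc(u^\mu g)=t_\psi$.

Since $g_1u^\mu g_2\sim u^\mu g_2\varphi(g_1)$, the set $\Ss_0$ contains every matrix with elementary divisors $u^\mu$ and $\lc=t_\psi$. The same then holds for every non-decreasing $\mu'$ with $\sigma_i(\mu')\ge\sigma_i(\mu)$ for all $i$ and $\sigma_n(\mu')=\sigma_n(\mu)$. This is the usual closure relation between Schubert cells. It is realized, one coroot at a time and with constant determinant, by letting $z$ tend to $0$ in blocks $\bigl(\begin{smallmatrix}u^i&zu^{i-1}\\0&u^j\end{smallmatrix}\bigr)$.

By Lemma \ref{different}, $\rb=V(X)$ with $X$ of height at most $4q\delta$. As $\det\rb=\psi$, we have $\lc(X)=t_\psi$, and the valuation of $\det X$ is congruent to $\sigma_n(\mu)$ modulo $q-1$. Choose $\kappa\in\ZZ^n$, with entries differing by at most $1$, such that the determinant of $X'=u^{-\kappa}Xu^{q\kappa}$ has valuation $\sigma_n(\mu)$. The exponents $\mu'$ of the elementary divisors of $X'$ lie in an interval of length $4q\delta+q+1$, and every gap of $\mu$ is at least this large. So $\sigma_i(\mu')\ge\sigma_i(\mu)$ for all $i$. Therefore $X'\in\Ss_0$, and $\rb\in\YY$.
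\end{proof}

\section{Potentially crystalline lifts}\label{lifts}
Let $\rho_0$ be as in Theorem \ref{A}. Let $\Omega$ be the set of potentially crystalline $\rho:\GF\to\GL_n(\Zbar)$ with the same $\HT$ and $\WW$ as $\rho_0$. Let $L$ be a large finite extension of $\Qp$, with integers $\OO$, uniformizer $\varpi_L$ and residue field $\FF$. After a ramified extension of coefficients, any representation has a lattice with semisimple reduction. So we may assume that the reduction $\rb_0$ of $\rho_0$ is semisimple.

We recall the following from \cite[\S\S4.5--4.8]{eg}. There is a stack $\mathcal C$ of Breuil--Kisin--Fargues modules, with a proper morphism to $\XX$. It is a $p$-adic formal algebraic stack, flat and topologically of finite type over $\OO$. Its $\Zbar$-points give exactly the potentially crystalline representations with the weights and inertial type of $\rho_0$. On a smooth chart $\Spf A$, the modules $D_{\mathrm{pcris}}$, with Frobenius and descent data, are interpolated by a projective module over $A[1/p]$.

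So the trace of each element of the Weil group is a function in $A[1/p]$. Set these functions equal to their values at $\rho_0$ and take the flat closure. This defines a closed substack $\mathcal C_0$. Its scheme-theoretic image $\mathcal Z\subseteq\XX$ is a $p$-adic formal algebraic stack \cite[Prop.~A.21]{eg}. Every element of $\Omega$ is a point of $\mathcal Z$. Every $k$-point of $\mathcal Z$ lifts to $\mathcal C_0$ by properness, and then to a $\Zbar$-point by flatness. Thus
\begin{equation}\label{points}
\mathcal Z(k)\ \text{ is the set of reductions of elements of }\Omega.
\end{equation}

Let $R$ be the reduced flat quotient of the framed deformation ring of $\rb_0$ whose $\Zbar$-points are the lifts in $\Omega$. The generic fibre of Kisin's potentially crystalline deformation ring has pure dimension $n^2+d\ell$ \cite[Thm.~3.3.8]{kisin}. It maps to the variety of semisimple Weil representations of the given inertial type \cite[\S4]{six}, which has dimension at most $n$, and $\Spec R[1/p]$ is a reduced fibre of this map. Hence all components of $R[1/p]$ and of $R/\varpi_L$ have dimension at least $n^2+d\ell-n$. The map $\Spf R\to\XX$ factors through $\mathcal Z$. As the special fibre of $\mathcal Z$ is algebraic, we get a morphism $\Spec R/\varpi_L\to\mathcal Z$.

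Call a representation over $A=\FF[[s]]$ \emph{algebraic} if it comes from a point $\Spec A\to\Xr$. The next lemma is proved in the same way as the corresponding statement for representations of finite height.

\begin{lem}\label{subquot}
If $\rho$ is algebraic, so is every stable lattice in a subquotient of $\rho[1/s]$.
\end{lem}
\begin{proof}
Let $D$ be the $(\varphi,\Gamma)$-module of $\rho$ over $A((z))$, with $z$ as in \S\ref{triangular}, and let $\widehat D$ be its $s$-adic completion. Choose a free $\varphi$-stable $A[[z]]$-lattice $\MM\subset D$ and an integer $H$ with $z^H\MM\subseteq\varphi^*\MM$. Let $\widehat D'\subseteq\widehat D$ correspond to a subrepresentation, and let $D'_j$ be its image in $D/s^j$. The lattices $\MM_j=D'_j\cap(\MM/s^j)$ have height at most $H$, and so do their images in the $D'_i$ for $i\le j$.

If two $\varphi$-stable lattices of height at most $H$ are nested with quotient of exponent $z^a$, then $qa\le a+H$, so $a\le H$. By compactness, the image of $\MM\cap\widehat D'$ in $\MM_j$ therefore contains $z^H\MM_j$. So $D\cap\widehat D'$ is an \'etale $(\varphi,\Gamma)$-submodule of $D$ with completion $\widehat D'$. Such submodules, and torsion-free quotients by them, are projective and inherit the continuity of $\Gamma$. Every lattice in a subquotient embeds in a torsion-free quotient of $\rho$.
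\end{proof}

\begin{prop}\label{stable}
If $d\ge n^2+n$, then some one-dimensional point of $\Spec R/\varpi_L$ carries an absolutely irreducible representation.
\end{prop}
\begin{proof}
Suppose not. Let $(R^{\mathrm{ps}},\mathfrak m)$ be the pseudodeformation ring of $\rb_0$. For each of the finitely many proper decompositions $\rb_0\cong\rb_1\oplus\rb_2$, form the completed tensor product of the framed versal rings of the reduced Emerton--Gee stacks at $\rb_1$ and $\rb_2$. It is an $R^{\mathrm{ps}}$-algebra of dimension at most $j:=n^2+d\ell-d$. By prime avoidance there are $f_1,\dots,f_j\in\mathfrak m$ which have the same zero set as $\mathfrak m$ in the spectrum of each of these algebras. Put
$$R'=R/(f_i-f_i(\rho_0))_i.$$
Let $\Omega'$ be the set of $\rho\in\Omega$ with semisimplified reduction $\rb_0$ and $f_i(\rho)=f_i(\rho_0)$ for all $i$. Its elements are, up to conjugacy over $\Qbar$, the points of $R'$.

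The representation at a one-dimensional point of $\Spec R'/\varpi_L$ is algebraic and, by assumption, becomes reducible over a finite extension. By Lemma \ref{subquot}, its pseudorepresentation comes from a point of one of the algebras above. The $f_i$ vanish there, hence so does $\mathfrak m$. It follows that $\mathfrak m^aR'\subseteq\varpi_LR'$ for some $a$. Thus $|x(\rho)|\le|\varpi_L|^{1/a}$ for all $x\in\mathfrak m$ and $\rho\in\Omega'$.

Framed representations with residual pseudorepresentation that of $\rb_0$ are parametrized by the $\mathfrak m$-adic completion of an $R^{\mathrm{ps}}$-algebra of finite type \cite[\S3]{we}. The inequalities just obtained cut out an affinoid in its generic fibre. By \cite[Thms.~B, C]{bc}, the locus in this affinoid which is crystalline over a fixed extension and has given weights is Zariski closed, and $D_{\mathrm{cris}}$ varies analytically on it. So $\Omega'$ is the set of $\Qbar$-points of an affinoid.

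The dimension of $R'[1/p]$ at $\rho_0$ is at least $d-n\ge n^2$. The conjugates of the irreducible representation $\rho_0$ account for only $n^2-1$ dimensions. So some trace function $g$ takes infinitely many values on $\Omega'$. Choose a non-zero polynomial $P$ over $\OO$ such that $P(g)$ has a zero on every component of $\Spec R'[1/p]$.

By the maximum modulus principle, $|P(g)|$ attains a positive maximum on $\Omega'$, hence at a point of $R'$. A power of $P(g)$, divided by a power of $\varpi_L$, is then bounded by $1$ on the component through this point, and has absolute value $1$ at the point. It lies in the normalization of that component \cite[Prop.~7.3.6]{dj}. The normalization is a local ring, so the function is a unit. But it has a zero, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Take $C(n)=\max(C(n,n),\,n^2+n)$. Choose a component of $\Spec R/\varpi_L$ through the point given by Proposition \ref{stable}. It maps into a component $\YY$ of $\mathcal Z_{\mathrm{red}}$, which we may take to be geometrically irreducible by enlarging $L$. Then
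$$n^2+\dim\YY=\dim R_{\YY}\ge n^2+d\ell-n.$$
All elements of $\Omega$ have the same determinant. So $\YY$ satisfies the hypotheses of Theorem \ref{C} with $c=n$. Hence $\rb\in\YY$, and \eqref{points} provides the lift.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
We only have to find $\rho_0$, which is done as in \cite[\S3]{bs}. Take the $\varphi$-module with descent data whose Weil representation has semisimplification $\bigoplus\alpha_j$ and a single Jordan block for each distinct character. It has finitely many subobjects. For each $\sigma$, choose a flag in general position with respect to all of them, with jumps $h_{\sigma,j}$. A subobject of rank $i$ then receives the $i$ smallest jumps at every $\sigma$. By the inequalities, the filtered module is weakly admissible and has no proper non-zero weakly admissible subobject. It comes from an irreducible representation by \cite{cf}.
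\end{proof}

\appendix
\section{Two lemmas on minors}
We prove the two statements used in \S\ref{diagonal}. The first is an analogue of Laffaille's theorem on the existence of strongly divisible lattices.

\begin{lem}\label{integral}
Let $\KK$ be a valued field with value group $\mathbb R$. Let $g_1,\dots,g_m\in G(\KK)$ be upper triangular, and let $t$ be the product of their diagonals. Suppose that $v(t_1\cdots t_i)>0$ for $0<i<n$ and $v(t_1\cdots t_n)=0$. Suppose also that for each $i<n$ some $g_j$ has a non-zero $(i,i+1)$-entry. Then a transformation \eqref{gauge} over $\KK$ moves all the $g_j$ into $G(\OO_\KK)$.
\end{lem}
\begin{proof}
For $\tau\in T(\KK)$ with valuation vector $\xi\in\mathbb R^n$, write $g_j\tau\in N^-(\KK)\,\tau'\,G(\OO_\KK)$, and let $F_j(\xi)$ be the valuation vector of $\tau'$. If $\Delta_I$ denotes the minor on the first $i$ rows and the columns in $I$, then
$$\sigma_i(F_j\xi)=\min_{|I|=i}\Bigl(v(\Delta_I(g_j))+\sum_{l\in I}\xi_l\Bigr).$$
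We need a fixed point of $\Psi=F_1\circ\dots\circ F_m$. This continuous map preserves the hyperplane $\sigma_n=0$. If it has no fixed point there, then Brouwer's theorem, applied to $\Psi$ followed by the radial retraction onto a large ball, gives points $\xi^{(\nu)}\to\infty$ with $\Psi\xi^{(\nu)}=\theta_\nu\xi^{(\nu)}$ and $\theta_\nu\ge1$. We may assume that $\xi^{(\nu)}/|\xi^{(\nu)}|\to\xi$.

Let $F_j^\infty$ be given by the formula above with all finite $v(\Delta_I)$ replaced by $0$. Then $F_1^\infty\cdots F_m^\infty\xi=\theta\xi$ with $\theta\ge1$. Comparing matrix entries in the definition of $F_j$ shows that $F_j^\infty$ does not decrease the least coordinate. The least coordinate of $\xi$ is negative, so $\theta=1$. No $F_j^\infty$ increases any $\sigma_i$, because $\Delta_i(g_j)\ne0$. Hence each $F_j^\infty$ fixes $\xi$. Taking $I=\{1,\dots,i-1,i+1\}$ and a suitable $j$, we get $\xi_i\le\xi_{i+1}$ for all $i$.

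Choose $i$ with $\xi_i<\xi_{i+1}$. Then $\sigma_i(\xi)<0$. For large $\nu$, the minimum defining $\sigma_i$ is attained at $I=\{1,\dots,i\}$ in each of the $m$ steps. So
$$\sigma_i(\Psi\xi^{(\nu)})=\sigma_i(\xi^{(\nu)})+v(t_1\cdots t_i)>\sigma_i(\xi^{(\nu)})\ge\theta_\nu\sigma_i(\xi^{(\nu)}),$$
which is a contradiction.
\end{proof}

\begin{lem}\label{contact}
For $0\le a\le e$, the subset of $\bG^m$ where $\Ha_i\equiv0\pmod{u^a}$ for all $i<n$ has codimension at least $a(n-1)$.
\end{lem}
\begin{proof}
We use the antidiagonal degeneration of minors, as in \cite[Ch.~16]{ms}. The equations are homogeneous on the vector space $M_n(k[u]/u^e)^m$. Give weight $rs$ to every coefficient of an $(r,s)$-entry. Passing to the terms of least weight can only increase the dimension of the zero set. By the rearrangement inequality, these terms are, up to sign, the first $a$ coefficients of $\prod_j\prod_{r+s=i+1}(g_j)_{rs}$.

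Different values of $i$ involve disjoint sets of variables. A product of independent series vanishes to order $a$ on a finite union of linear subspaces of codimension $a$. The lemma follows.
\end{proof}

\end{document}
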